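\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,latexsym}
\usepackage{fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newcommand{\A}{{\bf A}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Ind}{\operatorname{Ind}}

\begin{document}

\title{Central Values of Rankin--Selberg $L$-Functions for $GL_n\times GL_m$
with $m\ge n/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a cuspidal representation of $GL_n$ over a number field, and let
$n/2\le m\le n-2$. We prove that there are infinitely many cuspidal
representations $\tau$ of $GL_m$, with any prescribed unitary central
character, such that $L(1/2,\pi\times\tau)\ne0$. The proof computes in two ways
a torus period of a Whittaker--Speh--Shalika coefficient of $\pi$ whose
stabilizer contains $GL_2$. One computation leads to the Rankin--Selberg
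integrals, and the other to Eisenstein series on $GL_2$.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}
Let $F$ be a number field with ring of adeles $\A$. Cuspidal representations
are always irreducible and unitary. Fix a cuspidal representation $\pi$ of
$GL_n(\A)$, with central character $\omega_\pi$. For a cuspidal representation
$\tau$ of $GL_m(\A)$, we write $L(s,\pi\times\tau)$ for the complete
Rankin--Selberg $L$-function.

It is an open problem to decide, given $\pi$ and $m<n$, whether there is a
$\tau$ with $L(1/2,\pi\times\tau)\ne0$. Since $\tau$ may be twisted by
$|\det|^{it}$, one has to restrict its central character. The usual requirement
is that it have finite order, and for $m\ge2$ one may even ask that it be fixed.
It is also essential that $\tau$ be cuspidal, since Eisenstein series move in
continuous families.

For $m=1$ and $n=2$ the problem was solved by Shimura \cite{Sh} and Rohrlich
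\cite{R}. Over $\mathbb Q$, the case $m=1$ was settled by Luo \cite{L} for
$n=3$ and by Radziwi{\l}{\l} and Yang \cite{R-Y} for $n=4$. At the other end,
when $m=n-1$, the global integral is a reductive period, and more is known. See
Jana and Nunes \cite{J-N}, who obtain simultaneous non-vanishing under
hypotheses on the ramification. The closest result in between is due to Blomer,
Li and Miller \cite{B-L-M}. They found a reciprocity formula for the first moment
on $GL_4\times GL_2$, and deduced non-vanishing for self-dual cusp forms $\pi$ on
$SL_4(\mathbb Z)$. As far as we know, no case with $n\ge5$ and $m\le n-2$ has
been established for general $\pi$.

We settle the problem for all $m$ between $n/2$ and $n-2$.
\begin{theorem}\label{th1}
Assume that $n/2\le m\le n-2$. Let $\pi$ be any cuspidal representation of
$GL_n(\A)$, and let $\omega$ be any unitary character of
$F^*\backslash\A^*$. Then there are infinitely many cuspidal representations
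$\tau$ of $GL_m(\A)$, with central character $\omega$, such that
$L(1/2,\pi\times\tau)\ne0$.
\end{theorem}
Replacing $\omega$ by $\omega|\cdot|^{imt}$, we get the same statement at every
point of the critical line. If $\pi$ is tempered at the archimedean places, then
by \cite{J-S1} the archimedean factor has no pole on that line, so the statement
also holds for the finite part of the $L$-function. We deduce Theorem \ref{th1}
from a more precise result.
\begin{theorem}\label{th2}
With $n,m,\pi,\omega$ as above, let $v$ be a finite place at which $\pi$ and
$\omega$ are unramified. Let $\rho$ be an irreducible supercuspidal
representation of $GL_m(F_v)$ with central character $\omega_v$. If $n=2m$ and
$\omega_{\pi,v}\omega_v^2=1$, assume also that
$\epsilon(1/2,\pi_v\times\rho,\psi_v)\ne-1$. Then there is a cuspidal
representation $\tau$ of $GL_m(\A)$, with central character $\omega$, such that
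$\tau_v\cong\rho$ and $L(1/2,\pi\times\tau)\ne0$.
\end{theorem}
Unlike \cite{B-L-M}, we do not control the ramification of $\tau$ away from
$v$. Our method says nothing when $m<n/2$. The same threshold appears in the
local converse theorem \cite{J-L}.

Our argument resembles Ginzburg's work on generating functions \cite{G1,G2}. To
study a Rankin--Selberg integral, he introduces an auxiliary integral built from
a Whittaker--Speh--Shalika functional, whose character is fixed by a diagonally
embedded $GL_r$. The auxiliary integral is then computed twice. Exchanging roots
turns it into the Rankin--Selberg integral, while the principal series of $GL_r$
give its value. In \cite{G2} this is a local unramified argument for a residual
representation. We use the root exchange globally, for the cuspidal representation $\pi$ itself,
with $r=2$.

When $m\ge n/2$ we attach to a cusp form in $\pi$ a Fourier coefficient $\Phi$
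of this type, which is a function on $GL_2(F)\backslash GL_2(\A)$. Our auxiliary
integral is
\begin{equation}\label{I}
I(\Phi)=\int\limits_{F^*\backslash\A^*}
\Phi\begin{pmatrix}1&\\&t^{-1}\end{pmatrix}\mu(t)\,d^*t,
\qquad \mu=\omega_\pi\omega .
\end{equation}
For $n=4$ and $m=2$, the function $\Phi$ is the Shalika coefficient used in
\cite{J-S2}.

Section \ref{not} contains the definitions and the root exchange. In Section
\ref{first} we show that $I$ vanishes, for all data outside $v$, if the central
values in Theorem \ref{th2} all vanish. In Section \ref{second} we compute $I$
spectrally on $GL_2$. The period \eqref{I} of an Eisenstein series is a product
of Hecke $L$-values which is almost never zero. Hence the vanishing of $I$ forces
a linear relation among finitely many values of the constant term of $\Phi$. In
Section \ref{local} we transfer this relation to the Whittaker functional of
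$\pi_v$, and show that it is false. We do not need to estimate any
Kloosterman sum or any moment.

\section{Notations}\label{not}
Fix a nontrivial character $\psi$ of $F\backslash\A$, and use self-dual measures
on additive groups. Write $[H]=H(F)\backslash H(\A)$. Let $N_r$ be the group of
upper unipotent matrices in $GL_r$, with its Whittaker character, and put
$N=N_n$. From now on $v$ and $\rho$ are as in Theorem \ref{th2}. Let
$\mathfrak o$ be the ring of integers of $F_v$, let $\varpi$ be a uniformizer,
and give $\mathfrak o^*$ volume one. We realize $\pi=\pi_v\otimes\pi^v$ on smooth
vectors, and view $\xi\otimes\varphi$, for $\xi\in\pi_v$ and $\varphi\in\pi^v$,
as a cusp form. The Whittaker function of $\xi$ is $W_\xi$.

Put $c=n-m$ and $k=m-c$, so that $2\le c\le m$ and $k\ge0$. Let
$e_1,\dots,e_n$ be the standard basis of column vectors, and set
$$x_j=e_{k+j},\qquad y_j=e_{m+j}\qquad(1\le j\le c).$$
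For basis vectors $\alpha,\beta$, let $h[\alpha,\beta]$ be the entry of $h$ in
row $\alpha$ and column $\beta$, and let $(\alpha,\beta)$ be the corresponding
root subgroup. Embed $GL_m$ in the upper left corner, and put
$z(t)=\diag(tI_m,I_c)$.

Embed $G=GL_2$ in $GL_n$ by letting it fix $e_1,\dots,e_k$ and act on each of the
planes $\langle x_j,y_j\rangle$. For $g\in G$, the symbol $\det g$ means the
$2\times2$ determinant. Let $B$ be the upper triangular subgroup of $G$, and let
$N_G$ be its unipotent radical. Put
$$d(t)=\begin{pmatrix}1&\\&t^{-1}\end{pmatrix},\qquad
w=\begin{pmatrix}&1\\1&\end{pmatrix}.$$
In $GL_n$ we have $z(t)=t\cdot d(t)$.

For $a\ge0$, give $y_j$ the weight $j$ and $x_j$ the weight $j-a$. Let $H_a$ be
the product of the root subgroups $(\alpha,\beta)$ such that
$\beta\in\{x_j,y_j: j\ge2\}$, and either $\alpha\in\{e_1,\dots,e_k\}$ or the
weight of $\beta$ exceeds that of $\alpha$ by at least one. This is a unipotent
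group, and it fixes $e_1,\dots,e_k,x_1,y_1$. On each of these groups $H$ we use
the character
\begin{equation}\label{char}
\psi_H(h)=\psi\Big(\sum_{j=1}^{c-1}\big(h[x_j,x_{j+1}]+h[y_j,y_{j+1}]\big)\Big),
\end{equation}
and for a cusp form $\theta$ we write
$\theta^H(g)=\int_{[H]}\theta(hg)\psi_H^{-1}(h)dh$. The sum in \eqref{char} is
the trace of $h$ against a matrix which commutes with $G$. Hence $B$ normalizes
every $H_a$ and preserves its character.

The two extreme groups are $U=H_0$ and $V=H_{c-1}$. The pair $(U,\psi_U)$ is
normalized by all of $G$. When $k=0$ it is, after reordering the basis, the
Whittaker--Speh--Shalika pair of \cite{G2} with blocks of size two. On the other
hand $V=YY'$, where $Y\subset N$ and $Y'\subset N_m$ consist of the matrices whose
nonzero off-diagonal entries lie in the last $c-1$ columns of $GL_n$ and of $GL_m$
respectively. The group $Y$, with the character \eqref{char}, is the one which
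occurs in the Rankin--Selberg integral.

Let $J_U$ and $J_V$ be the twisted Jacquet modules of $\pi_v$ with respect to
$(U,\psi_U)$ and $(V,\psi_V)$. The group $G(F_v)$ acts on $J_U$, and $B(F_v)$ acts
on $J_V$. The function $(\xi\otimes\varphi)^U$ on $G(\A)$ depends only on the
class of $\xi$ in $J_U$. Similarly, $(\xi\otimes\varphi)^V$ on $B(\A)$, and
$W_\xi$ on $B(F_v)$, depend only on its class in $J_V$. We use the same letter
for a vector and its class.

Let $X_0$ be the product of the groups $(y_i,x_j)$ with $i<j$, and $X_1$ the
product of the groups $(x_j,y_i)$ with $2\le i\le j$. For $b\in B$ with diagonal
entries $t_1,t_2$, put $\delta(b)=|t_1/t_2|^{-c(c-1)/2}$. The next statement is
a form of the root exchange in \cite{G1,G2}. Organizing it by a deformation of
weights follows \cite{G-G-S}.

\begin{proposition}\label{exch}
There is an isomorphism $\iota:J_U\to J_V$ with the following properties.

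(a) The maps $\iota$ and $\iota^{-1}$ are given by iterated integration over
$X_0(F_v)$ and $X_1(F_v)$ respectively. For $b\in B(F_v)$ we have
$\iota(b\eta)=\delta(b)\,b\,\iota(\eta)$.

(b) For every $\varphi\in\pi^v$ there is $\varphi_1\in\pi^v$, and for every
$\varphi_1$ there is $\varphi$, such that
$$(\eta\otimes\varphi)^U(b)=\delta(b)\,(\iota\eta\otimes\varphi_1)^V(b)
\qquad\text{for all }\eta\in J_U,\ b\in B(\A).$$
\end{proposition}
\begin{proof}
We pass from $H_a$ to $H_{a+1}$ for $a=0,\dots,c-2$. Put $C=H_{a+1/2}$. Let $X'$
be the product of the groups $(y_i,x_{i+a+1})$ for $1\le i\le c-a-1$, and let $X$
be the product of the groups $(x_{i+a},y_i)$ for $2\le i\le c-a$. Then $H_a=CX'$
and $H_{a+1}=CX$. For the parameter $a+1/2$, the roots in $X$ and $X'$ have weight
difference $1/2$. So these abelian groups normalize $(C,\psi_C)$, and
$[X',X]\subset C$. Under the pairing $\psi_C([u',u])$, the root of $X'$ with index
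$i$ pairs only with the roots of $X$ with index $i+1$ and $i$. The matrix of the
pairing is triangular, with diagonal entries $\pm1$, so the pairing is perfect.

Expanding along $[X]$, as in \cite[Section 7.1]{G-R-S}, we get
\begin{equation}\label{ex1}
\theta^{CX'}(g)=\int\limits_{X'(\A)}\theta^{CX}(u'g)\,du'.
\end{equation}
Locally, the class of $u'\eta$ in the Jacquet module for $CX$ vanishes when $u'$
lies outside a compact subset of $X'(F_v)$. Thus $\eta\mapsto\int u'\eta\,du'$
maps the Jacquet module for $CX'$ to the one for $CX$. By Fourier inversion it is
an isomorphism, whose inverse is integration over $X(F_v)$.

Both integrals over $X'$ are integrals over $C\backslash CX'$, and $B$ normalizes
$C$, $CX$, $CX'$ and their characters. So moving $b$ past $u'$ produces only the
factor $|t_1/t_2|^{-\dim X'}$. The groups $X'$, for all $a$, make up $X_0$, which
has dimension $c(c-1)/2$. The groups $X$ make up $X_1$. This proves (a).

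For (b), write $\varphi$ as a finite sum of vectors
$\int_{X(\A^v)}\beta(u)u\varphi'du$, by \cite{D-M}. For $b\in B(\A)$ we have
$\theta^{CX}(bu'u)=\psi_C([u',u])\theta^{CX}(bu')$. Hence, in \eqref{ex1} with
$g=b$, the integration outside $v$ replaces each summand by
$\int_{X'(\A^v)}\widehat\beta(u')u'\varphi'du'$. This vector depends neither on $b$
nor on $\eta$. Conversely, by \cite{D-M} every $\varphi_1$ is a finite sum of
vectors of the last form, with $\beta$ a Schwartz function. Composing the steps
gives (b).
\end{proof}

We now choose the data at $v$. Let $W_0$ be a $\psi_v$-Whittaker function of the
contragredient $\tilde\rho$, with $W_0(1)=1$. It has compact support modulo $N_m$
and the center. By \cite{G-K} there is $\xi\in\pi_v$ such that, for
$h\in GL_m(F_v)$,
\begin{equation}\label{xi}
W_\xi(h)|\det h|^{-\frac{c-1}2}=
\begin{cases}W_0(h)&\text{if }0\le\operatorname{ord}\det h<m,\\
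0&\text{otherwise.}\end{cases}
\end{equation}
The right hand side is an integral of unramified twists of $W_0$. It is therefore
fixed by the projector onto the Bernstein component of $\tilde\rho$, see
\cite{B}. Applying this projector, and averaging over $z(\mathfrak o^*)$, we may
assume that $\xi$ lies in that component of $\pi_v|_{GL_m(F_v)}$ and is fixed by
$z(\mathfrak o^*)$. By \eqref{xi},
\begin{equation}\label{A}
\int\limits_{F_v^*}W_\xi(z(t)h)\,\omega(t)\,|\det z(t)h|^{-\frac{c-1}2}d^*t=W_0(h).
\end{equation}

Put $\eta=\iota^{-1}\xi\in J_U$. It is fixed by $d(\mathfrak o^*)$. Let
$\mathcal X$ be the space of the functions
\begin{equation}\label{Phi}
\Phi(g)=|\det g|^{\frac{k(c-1)}2}(\eta\otimes\varphi)^U(g),
\qquad g\in G(\A),\quad\varphi\in\pi^v .
\end{equation}
They are left invariant under $G(F)$, and $\mathcal X$ is stable under right
translation by $G(\A^v)$. When $k=0$ they have central character $\omega_\pi$.

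These functions and their derivatives are rapidly decreasing on $[G]$, modulo the
center if $k=0$. Indeed, the rapid decay of a cusp form $\theta$ means that, for
$h\in GL_n(\A)$, nonzero $y\in F^n$ and every $M>0$, we have
$\theta(h)\ll(\|h^{-1}y\|\,|\det h|^{1/n})^M$, where $\|\cdot\|$ is the adelic
height. The group $U$ fixes $\langle x_1,y_1\rangle$ and $e_1,\dots,e_k$. Taking
$y\in\langle x_1,y_1\rangle$ gives decay in the cusp of $G$ and, if $k>0$, in one
direction along its center. Taking $y=e_1$ gives decay in the other direction. In
particular \eqref{I} converges. In the same way $\theta^Y$ is rapidly decreasing
on $[GL_m]$.

\section{First Computation of integral $I$}\label{first}
In this section we relate $I$ to the central values.

\begin{proposition}\label{prop2}
Assume that $L(1/2,\pi\times\tau)=0$ for every cuspidal $\tau$ with central
character $\omega$ and $\tau_v\cong\rho$. Then $I(\Phi)=0$ for all
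$\Phi\in\mathcal X$.
\end{proposition}
\begin{proof}
For $\varphi_1\in\pi^v$ and $h\in GL_m(\A)$, put
$$P(h)=\int\limits_{F^*\backslash\A^*}(\xi\otimes\varphi_1)^Y(z(t)h)\,\omega(t)\,
|\det z(t)h|^{-\frac{c-1}2}d^*t .$$
Take $b=d(t)$ in Proposition \ref{exch}(b). Since $z(t)=t\cdot d(t)$ and
$k+c=m$, we find that for a suitable $\varphi_1$
\begin{equation}\label{fir1}
I(\Phi)=\int\limits_{F^*\backslash\A^*}(\xi\otimes\varphi_1)^V(z(t))\,\omega(t)\,
|t|^{-\frac{m(c-1)}2}d^*t=\int\limits_{[Y']}P(u)\psi_V^{-1}(u)\,du .
\end{equation}
So it is enough to prove that $P=0$.

The function $P$ has central character $\omega^{-1}$, and it is rapidly
decreasing modulo the center. It is cuspidal, because $\xi$ lies in a
supercuspidal component for $GL_m(F_v)$. Let $\phi$ be a factorizable vector in a
cuspidal representation $\tau$ with central character $\omega$. The integral of
$P\phi$ over $[GL_m]$ modulo the center is the value at $s=1/2$ of
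$$\int\limits_{[GL_m]}(\xi\otimes\varphi_1)^Y(h)\phi(h)|\det h|^{s-\frac c2}dh .$$
This is the global Rankin--Selberg integral, see \cite{J-PS-S2,C}. It is the
product of the entire function $L(s,\pi\times\tau)$, of the local integral at
$v$, and of another entire function. By \eqref{xi} the local integral at $v$ is
entire. By \eqref{A}, its value at $s=1/2$ is the invariant pairing of $W_0$ with
a Whittaker function of $\tau_v$. This is zero unless $\tau_v\cong\rho$, and in
that case the $L$-function vanishes by assumption. Thus $P$ is cuspidal and
orthogonal to all cusp forms, so $P=0$.
\end{proof}

\section{Second Computation of integral $I$}\label{second}
In this section we study $I$ by means of the spectral decomposition of $G$. We
first introduce some local operators.

Put $\mu_0=\mu_v(\varpi)$. Choose $J\ge1$ such that $\eta$ is fixed by the
principal congruence subgroup of $G(\mathfrak o)$ of level $\varpi^J$. Let $f$ be
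a function on $N_G(F_v)\backslash G(F_v)$ which is right invariant under this
subgroup and under $d(\mathfrak o^*)$. Define
$$L_+f(g)=\mu_0f(d(\varpi)g),\qquad L_-f(g)=\mu_0^{-1}f(\diag(\varpi,1)g),\qquad
F_j(f)=\mu_0^jf\left(\begin{pmatrix}1&\\1&1\end{pmatrix}d(\varpi^j)\right).$$
We have
$$\begin{pmatrix}1&\\1&1\end{pmatrix}d(t)=d(t)\begin{pmatrix}1&\\t&1\end{pmatrix}
=\begin{pmatrix}1&1\\&1\end{pmatrix}w\,d(-t)\begin{pmatrix}1&t^{-1}\\&1\end{pmatrix}.$$
It follows that
\begin{equation}\label{tails}
\begin{aligned}
F_j(f)&=\mu_0^jf(d(\varpi^j)),&\quad F_j(L_+f)&=F_{j+1}(f)&&\quad(j\ge J),\\
F_j(f)&=\mu_0^jf(wd(\varpi^j)),&\quad F_j(L_-f)&=F_{j-1}(f)&&\quad(j\le-J).
\end{aligned}
\end{equation}
Put $\ell(f)=\sum_{j\in\mathbb Z}F_j(f)$ when this converges absolutely. Also put
$$D(f)=\sum_{|j|<J}F_j\big((1-L_+)(1-L_-)f\big)+F_J\big((1-L_-)f\big)
+F_{-J}\big((1-L_+)f\big).$$
This is a fixed linear combination of finitely many values of $f$. If $\ell$
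converges on the translates of $f$ by $L_\pm$, then by \eqref{tails} the two
tails telescope, and
\begin{equation}\label{D}
D(f)=\ell\big((1-L_+)(1-L_-)f\big).
\end{equation}
If $f$ is an unramified character of the determinant, then $F_j(f)=\gamma^j$ and
$L_\pm f=\gamma^{\pm1}f$ for some $\gamma$. Summing the finite geometric series
gives $D(f)=0$.

For $\Phi\in\mathcal X$, let $\Phi_N$ denote its constant term along $N_G$. When
we apply the above operators to $\Phi_N$, we restrict it to $G(F_v)$.

\begin{proposition}\label{prop3}
Assume that $I(\Phi)=0$ for all $\Phi\in\mathcal X$. Then
$D(L_+^pL_-^r\Phi_N)=0$ for all $\Phi\in\mathcal X$ and all $p,r\in\mathbb Z$.
\end{proposition}
\begin{proof}
By approximation we may assume that $\Phi$ is finite under the maximal compact
subgroup of $G$ at infinity. We may also assume that the functions in
$\mathcal X$ have a unitary central character $\nu$. This is clear if $k=0$. If
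$k>0$, the ideles trivial at $v$ are dense in $F^*\backslash\A^*$, so $I$
vanishes on all translates of $\Phi$ by the center of $G(\A)$. Hence it vanishes
on the Fourier transform of $\Phi$ along the center at each unitary $\nu$. The
conclusion for $\Phi$ follows from the conclusion for these transforms by Fourier
inversion.

Now use the spectral expansion \cite{G-J}
\begin{equation}\label{spec}
\Phi=\Phi_{\rm cusp}+\Phi_{\rm res}+\int E(f_\chi)\,d\chi,\qquad
\Phi_N=\Phi_{\rm res}+2\int f_\chi\,d\chi .
\end{equation}
Here $\chi=(\chi_1,\chi_2)$ runs over the pairs of unitary Hecke characters with
product $\nu$. The vector $f_\chi\in\Ind(\chi)$ depends continuously on $\chi$, and
the intertwining operator takes $f_{(\chi_1,\chi_2)}$ to $f_{(\chi_2,\chi_1)}$. The
term $\Phi_{\rm res}$ is a finite sum of characters of the determinant, unramified
at $v$. The integrals converge absolutely at each point.

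{\sl Step 1. Making $I$ continuous.} Choose a finite place $v'\ne v$ at which
$\Phi$, $\mu$ and $\psi$ are unramified. Let $\varpi'$ be a uniformizer there, and
$q'$ the order of the residue field. On the spherical vector of an unramified
principal series $\Ind(\chi_{v'})$, consider the operator
$$e=\prod_{i=1,2}\ \prod_{\pm}\Big(d(\varpi')-\chi_i(\varpi')^{-1}{q'}^{\pm1/2}\Big),$$
where $d(\varpi')$ acts by right translation. The coefficients of this polynomial
in $d(\varpi')$ are symmetric in $\chi_1,\chi_2$, so they are given by spherical
Hecke operators. Therefore $e$ is defined on every function $\Psi$ on $[G]$ which
is spherical at $v'$.

On the value of a section at $1$, the element $d(\varpi')$ acts by
$\chi_2(\varpi')^{-1}{q'}^{-1/2}$. On its value at $w$ it acts by
$\chi_1(\varpi')^{-1}{q'}^{1/2}$. So $e$ takes the spherical vector to a section
vanishing at $1$ and at $w$. This is a polynomial identity in the Satake
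parameters, hence it holds for every spherical function on
$N_G(F_{v'})\backslash G(F_{v'})$. We conclude that
\begin{equation}\label{ct}
(e\Psi)_N(d(t))=(e\Psi)_N(wd(t))=0\qquad(t\in\A^*).
\end{equation}
As $|t|\to\infty$ the point $d(t)$ goes up the cusp, and as $|t|\to0$ the point
$wd(t)$ does. A smooth function of uniform moderate growth differs from its
constant term by a rapidly decreasing function \cite[I.2.10]{M-W}. So $I(e\Psi)$
converges for all such $\Psi$. By the same estimate and the Sobolev lemma, on
smooth $L^2$ vectors of a fixed level, $I(e\Psi)$ is bounded by an $L^2$ Sobolev
norm of $\Psi$.

{\sl Step 2. Separating the spectrum.} Let $\mathcal T$ be the spherical Hecke
algebra outside a finite set of places which contains $v$, $v'$ and all places
where $\Phi$ is not spherical. For $h\in\mathcal T$ we have $eh\Phi\in\mathcal X$,
so $I(eh\Phi)=0$. By strong multiplicity one \cite{J-S1}, the eigenvalues of
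$\mathcal T$ determine $\{\chi_1,\chi_2\}$ and distinguish it from the discrete
spectrum. Let $\Omega$ be a compact symmetric set of parameters $\chi$. By the
spectral theorem, the projection onto the corresponding part of the continuous
spectrum is a strong limit of elements of $\mathcal T$. These commute with
derivatives, so on $\Phi$ they converge in every Sobolev norm. Step 1 now gives
$\int_\Omega I(eE(f_\chi))d\chi=0$. Since $\Omega$ is arbitrary and the integrand is
continuous and symmetric, $I(eE(f_\chi))=0$ for all $\chi$.

The same argument applies to $h\Phi$, for any $h$ in the Hecke algebra of
$G(\A^{v,v'})$. Thus
\begin{equation}\label{van}
I(eE(hf_\chi))=0\qquad\text{for all such $h$ and all $\chi$.}
\end{equation}

{\sl Step 3. The period of an Eisenstein series.} Let $f\in\Ind(\chi)$ be
spherical at $v'$. Insert $|t|^s$ in $I(eE(f))$. By \eqref{ct} the result is entire
in $s$, and in a half plane it unfolds to the Hecke integral of the Whittaker
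function of $eE(f)$. At $s=0$ we obtain
$$I(eE(f))=e(\chi)\,
\frac{L(1/2,\chi_1\mu\nu^{-1})L(1/2,\chi_2\mu\nu^{-1})}{L^S(1,\chi_1\chi_2^{-1})}\,
Z(f).$$
Here $S$ is a large finite set of places, and $Z$ is the product of the
normalized local Hecke functionals. Each of these is nonzero, and the one at $v'$
is nonzero on the spherical vector. The number $e(\chi)$ is obtained from $e$ by
replacing $d(\varpi')$ by $\mu(\varpi')^{-1}$. It is nonzero, since all the
characters are unitary. So the factor in front of $Z(f)$ is nonzero for almost all
$\chi$.

On the unitary principal series $\Ind(\chi_v)$, the integral
$$f\mapsto\int_{F_v^*}f\left(\begin{pmatrix}1&\\1&1\end{pmatrix}d(t)\right)\mu(t)\,d^*t$$
converges absolutely and is not identically zero. It extends $\ell$, and we denote
it by the same letter. It transforms under $d(F_v^*)$ in the same way as the local
Hecke functional $Z_v$. Such a functional on an irreducible generic representation
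of $GL_2(F_v)$ is unique up to a scalar \cite{W}. Hence $Z_v$ is a nonzero multiple
of $\ell$.

Apply $\ell$ to the $v$-component of $f_\chi$. This gives a vector in the induced
representation of $G(\A^v)$ which is spherical at $v'$. Unitary principal series of
$GL_2$ are irreducible. So \eqref{van} shows that this vector is zero for almost
all $\chi$. In particular $\ell(f_\chi|_{G(F_v)})=0$ for almost all $\chi$.

{\sl Step 4.} The operators $L_\pm$ act on $f_\chi$ by scalars. By Step 3 and
\eqref{D}, we have $D(L_+^pL_-^rf_\chi)=0$ for almost all $\chi$. We saw above that
$D$ also annihilates the translates of $\Phi_{\rm res}$. Since $D$ involves only
finitely many values, the proposition follows from \eqref{spec}.
\end{proof}

\section{The Local Relation and the Proofs of the Theorems}\label{local}
\subsection{Passing to the Whittaker Functional}\label{pass}
For $g\in G(F_v)$, define
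$$f(g)=|\det g|^{\frac{k(c-1)}2}\,W_{\iota(g\eta)}(1).$$
The entries $(x_j,y_j)$ lie at distance $c\ge2$ from the diagonal, so the Whittaker
character of $N$ is trivial on $N_G$. By Proposition \ref{exch}(a), the function
$f$ is therefore left invariant under $N_G(F_v)$. It has the right invariance
required in Section \ref{second}.

\begin{proposition}\label{prop4}
Assume that $I(\Phi)=0$ for all $\Phi\in\mathcal X$. Then
$D(L_+^pL_-^rf)=0$ for all $p,r\in\mathbb Z$.
\end{proposition}
\begin{proof}
Fix $p$ and $r$. The functional $DL_+^pL_-^r$ has the form
$f'\mapsto\sum_ic_if'(g_i)$. Put
$$\xi'=\iota\Big(\sum_ic_i|\det g_i|^{\frac{k(c-1)}2}g_i\eta\Big),$$
and lift it to $\pi_v$. We must show that $W_{\xi'}(1)=0$.

Let $H$ be an algebraic subgroup of $N$, equipped with the restriction of the
Whittaker character. Let $\mathcal K(H)$ be the space of vectors $\xi''\in\pi_v$
such that $(\xi''\otimes\varphi_1)^H(1)=0$ for all $\varphi_1\in\pi^v$. The Whittaker
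character restricts to $\psi_V$ on $V$. So Propositions \ref{prop3} and
\ref{exch}(b), the latter with $b\in N_G(\A)$, show that
$\xi'\in\mathcal K(VN_G)$.

Suppose that $H$ is normal in $H'\subset N$. The functional
$\theta\mapsto\theta^H(1)$ is invariant under $H'(F)$, which is dense in $H'(F_v)$.
Since vectors in $\pi_v$ are smooth, $\mathcal K(H)$ is stable under $H'(F_v)$. The
coefficient $\theta^{H'}(1)$ is an integral of $\theta^H$ over
$H(\A)H'(F)\backslash H'(\A)$. Hence $\mathcal K(H)\subset\mathcal K(H')$.

Multiplying $VN_G$ by the terms of the lower central series of $N$, we reach $N$
by such steps. Thus $\xi'\in\mathcal K(N)$. The global Whittaker functional is
nonzero and factorizable, so $W_{\xi'}(1)=0$.
\end{proof}

\subsection{The Local Computation}\label{comp}
Put
$$\mathcal A=\int_{F_v^*}f(d(t))\mu(t)\,d^*t,\qquad
\mathcal B=\int_{F_v^*}f(wd(t))\mu(t)\,d^*t .$$
We will see that $\mathcal A$ converges, and that $\mathcal B$ does when $k=0$.

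\begin{proposition}\label{prop5}
We have $\mathcal A=1$. If $D(L_+^pL_-^rf)=0$ for all $p$ and $r$, then $n=2m$,
$\omega_{\pi,v}\omega_v^2=1$ and $\mathcal B=-1$.
\end{proposition}
\begin{proof}
For $b=\diag(t_1,t_2)$, Proposition \ref{exch}(a) gives
\begin{equation}\label{fb}
f(bg)=|\det bg|^{\frac{k(c-1)}2}\,\delta(b)\,
W_{\iota(g\eta)}\big(\diag(I_k,t_1I_c,t_2I_c)\big).
\end{equation}
In particular $f(d(t))\mu(t)=W_\xi(z(t))\omega(t)|t|^{-m(c-1)/2}$. So
$\mathcal A=W_0(1)=1$ by \eqref{A}.

For $g$ in a fixed compact set, \eqref{fb} has two consequences.

(i) The value $f(bg)$ is zero when $|t_1/t_2|$ is large. If $k>0$, it is also zero
when $|t_1|$ is small. This is the usual restriction on the support of a Whittaker
function.

(ii) There is $\varepsilon>0$ such that $f(bg)\ll|t_1/t_2|^\varepsilon$, as long as
$|t_1|$ is bounded above. To see this we reduce to $t_1=1$, using the center if
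$k=0$, and using (i) if $k>0$. It then remains to bound
$|t|^{-m(c-1)/2}W(z(t))$ as $t\to0$, for a Whittaker function $W$ of $\pi_v$. The
exponents of $W(z(t))$ are $|t|^{mc/2}$ times products of $m$ of the unramified
characters which induce $\pi_v$, see \cite{J-PS-S1}. By \cite{J-S1}, each of these
characters has real exponent of absolute value less than $1/2$. This gives (ii).

Put $o(p,r)=\ell(L_+^pL_-^rf)$. By \eqref{tails} and (ii), the series converges
absolutely, and for fixed $r$ we have $o(p,r)\to0$ as $p\to+\infty$. By \eqref{D},
the hypothesis says that $o(p,r)-o(p,r+1)$ does not depend on $p$. Hence
\begin{equation}\label{o1}
o(p,r)=o(p,r+1)\qquad\text{for all }p,r .
\end{equation}
Next fix $r$, and take $p$ very negative. By (i), the terms of $o(p,r)$ with
$|j|<J$ vanish. By \eqref{tails} and (i), each of the two tails can be completed to
a sum over $\mathbb Z$ without changing its value. We get
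\begin{equation}\label{o2}
o(p,r)=\mathcal A(r)+\mathcal B(p),
\end{equation}
where
$$\mathcal A(r)=\sum_{i\in\mathbb Z}\mu_0^i\,(L_-^rf)(d(\varpi^i)),\qquad
\mathcal B(p)=\sum_{i\in\mathbb Z}\mu_0^i\,(L_+^pf)(wd(\varpi^i)).$$
From \eqref{o1} and \eqref{o2} we see that $\mathcal A(r)$ does not depend on $r$.
So $\mathcal A(r)=\mathcal A=1$ for all $r$.

If $k>0$, then (i) gives $\mathcal A(r)=0$ for large $r$, a contradiction. So $k=0$,
that is $n=2m$. Now $f$ has central character $\omega_{\pi,v}$, and therefore
$L_-f=\kappa L_+f$ with $\kappa=(\omega_\pi\omega^2)(\varpi)^{-1}$. This gives
$\mathcal A(r)=\kappa^r\mathcal A$, so $\kappa=1$. Then $L_+$ and $L_-$ agree on the
translates of $f$. Consequently $\mathcal B(p)=\mathcal B$ and
$o(p,r)=o(p+r,0)$. By \eqref{o1} the function $o$ is constant, and it tends to zero,
so it vanishes. Finally \eqref{o2} gives $\mathcal A+\mathcal B=0$.
\end{proof}

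\subsection{The Case $n=2m$}\label{edge}
It remains to identify $\mathcal B$. Here $c=m$, and in $GL_n$ the element $w$ is
$\left(\begin{smallmatrix}&I_m\\I_m&\end{smallmatrix}\right)$.

\begin{proposition}\label{prop6}
If $n=2m$, then $\mathcal B=\epsilon(1/2,\pi_v\times\rho,\psi_v)$.
\end{proposition}
\begin{proof}
Let $X_2$ be the product of all the groups $(x_j,y_i)$ with $i\ge2$. For
$\xi'\in\pi_v$, put
$$\check W_{\xi'}(g)=\int_{X_2(F_v)}W_{\xi'}(wug)\,du .$$
The integrand has compact support \cite[(2.6)]{J-PS-S2}. The group $w^{-1}X_0w$ is
the product of the $(x_j,y_i)$ with $j<i$, so $X_2=(w^{-1}X_0w)X_1$. By Proposition
\ref{exch}(a),
$$W_{\iota w\iota^{-1}\xi'}(1)=\int_{X_1}\int_{X_0}W_{\xi'}(u_0wu_1)\,du_0\,du_1
=\check W_{\xi'}(1).$$
Taking $\xi'=d(t)\xi$, and using Proposition \ref{exch}(a) again, we find that
$\mathcal B=\check W_0(1)$, where for $h\in GL_m(F_v)$
$$\check W_0(h)=\int_{F_v^*}\check W_\xi(z(t)h)\,\omega(t)\,
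|\det z(t)h|^{-\frac{c-1}2}d^*t .$$

Let $\rho'$ be an unramified twist of $\rho$ with central character $\omega_v$, and
let $W'$ be a $\psi_v^{-1}$-Whittaker function of $\rho'$. In the dual integral of
the local functional equation \cite[Theorem 2.7]{J-PS-S2}, substitute
$w_m{}^th^{-1}$ for $h$, where $w_m$ is the long Weyl element, and move the
unipotent variable to the left of $h$. The equation then reads
\begin{multline*}
\int\limits_{N_m\backslash GL_m}\check W_\xi(h)W'(h)|\det h|^{s-\frac c2}dh\\
=\omega_v(-1)^{n-1}\gamma(s,\pi_v\times\rho',\psi_v)
\int\limits_{N_m\backslash GL_m}W_\xi(h)W'(h)|\det h|^{s-\frac c2}dh .
\end{multline*}
Both sides converge absolutely at $s=1/2$, since $\pi_v$ is unitary generic and
$\rho'$ is tempered. We have $\omega_v(-1)=1$. Also $\gamma=\epsilon$, since $\pi_v$
is unramified, $\rho'$ is supercuspidal and $m\ge2$. By \eqref{A} we obtain
$$\langle\check W_0,W'\rangle=\epsilon(1/2,\pi_v\times\rho',\psi_v)\,
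\langle W_0,W'\rangle ,$$
where the pairing is integration modulo $N_m$ and the center. The right hand side is
zero unless $\rho'\cong\rho$.

By the choice of $\xi$, the function $\check W_0$ lies in the Bernstein component of
$\tilde\rho$, and it has central character $\omega_v^{-1}$. So it is a finite sum of
Whittaker functions of the contragredients of the representations $\rho'$, and it is
determined by these pairings. Hence
$\check W_0=\epsilon(1/2,\pi_v\times\rho,\psi_v)W_0$. Now evaluate at the identity.
\end{proof}

\subsection{Conclusion}\label{end}
\begin{proof}[Proof of Theorem \ref{th2}]
Suppose that there is no such $\tau$. By Proposition \ref{prop2}, the integral $I$
vanishes on $\mathcal X$. Propositions \ref{prop4}, \ref{prop5} and \ref{prop6} then
give $n=2m$, $\omega_{\pi,v}\omega_v^2=1$ and
$\epsilon(1/2,\pi_v\times\rho,\psi_v)=-1$. This is the case which we excluded.
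\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Let $v$ be any finite place at which $\pi$, $\omega$ and $\psi$ are unramified. Let
$\rho_1$ be a simple supercuspidal representation of $GL_m(F_v)$ with trivial central
character. Its root number satisfies $\epsilon(1/2,\rho_1,\psi_v)^m=\pm1$, see
\cite{K-L}. Choose an unramified character $\lambda$ with $\lambda^m=\omega_v$, and
put $\rho=\rho_1\otimes\lambda$. Let $a$ be the exponent of the conductor of $\rho$.
If $n=2m$, then the multiplicativity of $\epsilon$-factors gives
$$\epsilon(1/2,\pi_v\times\rho,\psi_v)
=\omega_\pi(\varpi)^a\,\lambda(\varpi)^{2ma}\,\epsilon(1/2,\rho_1,\psi_v)^{2m}
=(\omega_\pi\omega^2)(\varpi)^a .$$
This equals $1$ when $\omega_{\pi,v}\omega_v^2=1$. So Theorem \ref{th2} applies to
$\rho$ in all cases. It gives a cuspidal $\tau$, with central character $\omega$ and
$L(1/2,\pi\times\tau)\ne0$, which is ramified at $v$. There are infinitely many
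choices of $v$, and each $\tau$ is ramified at only finitely many places. Hence there
are infinitely many such $\tau$.
\end{proof}

\end{document}
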